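# On the converse of Erdős's theorem for Bernoulli convolutions in non-reciprocal algebraic bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $(\beta,d)$-Bernoulli convolutions whose base is a non-reciprocal algebraic number, not an integer, in a bounded range. Once the number of equiprobable digits exceeds a constant depending only on that range, the measure is singular if $\beta$ is a PV number and has a continuous density otherwise. The proof rests on a relative form of Smyth's theorem on the Mahler measure. For two equiprobable digits, we show that the plastic number is the least non-reciprocal algebraic base giving a singular measure.

## 0. Introduction

Given $\beta>1$ and a probability vector $p=(p_0,\dots,p_{d-1})$, let $\mu_{\beta,p}$ be the law of $\sum_{j\ge1}\omega_j\beta^{-j}$, where the digits $\omega_j$ are independent with law $p$. This is the $p$-distributed $(\beta,d)$-Bernoulli convolution. We write $\nu_\beta$ when $p=(1/2,1/2)$. Erdős [Erd] proved that $\nu_\beta$ is singular when $\beta<2$ is a Pisot–Vijayaraghavan (PV) number, and Solomyak [Sol] proved that it is absolutely continuous for almost every $\beta<2$. Olivier, Sidorov and Thomas [OST] analyse Gibbs and multifractal properties in PV bases, since those were the bases known to give singular measures. We address the underlying question: do other bases give singular measures?

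For algebraic $\beta$, the dimension is determined by the Garsia entropy $h$ [Hoc]. Cheng, Fang, Ma and Zhang [CFMZ] recently proved, for two digits and non-Salem algebraic $\beta$, that absolute continuity is equivalent to $h>\log\beta$. They also report related results of Kittle–Kogler, Cohen and Hokanson. Continuous densities for some explicit bases near $1$ are obtained in [KK2].

The entropy criterion does not say which bases satisfy it. One has $h\le\log M(\beta)$, where $M$ is the Mahler measure, so the difficulty lies with numbers whose other conjugates only slightly exceed $1$ in modulus. For two digits, singular measures do occur in some non-PV bases [OA].

Our main result (Theorem 4.1) is an exact converse of Erdős's theorem, uniform in the degree and the height of $\beta$. *For each $B$ there is $d_0$ with the following property. If $d\ge d_0$ and $\beta\in(1,B]\setminus\mathbf Z$ is algebraic and non-reciprocal, then the uniform $(\beta,d)$-Bernoulli convolution is singular when $\beta$ is a PV number, and has a continuous density in every other case.* This covers, for instance, all non-integer bases of odd degree. It also holds for all slowly varying vectors $p$.

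In Section 2 we prove the arithmetic fact behind this. For bounded non-reciprocal $\beta$, the ratio $M(\beta)/\beta$ either equals $1$ or is bounded away from $1$ (Theorem 2.1). In Section 3 we turn such a gap into integrability of the Fourier transform (Theorem 3.1).

Section 4 contains the applications. There we also show that $\nu_\beta$ has an $L^2$ density for every non-reciprocal algebraic $\beta\le4/3$ other than the plastic number $\theta_0=1.3247\ldots$ (Theorem 4.4). For comparison, the entropy bound of Breuillard and Varjú [BV], combined with [Smy] and [CFMZ], gives absolute continuity for such bases up to $\theta_0^{0.44}=1.13\ldots$ Salem and transcendental bases are not decided here; see Remark 4.3.

## 1. Definitions and quoted results

**1.1. – Mahler measure –** We write $\mathbf T$ for the unit circle and $\|t\|$ for the distance from $t\in\mathbf R$ to $\mathbf Z$. The Mahler measure $M(G)$ of a nonzero Laurent polynomial is the geometric mean of $|G|$ on the unit torus. If $\alpha$ has primitive minimal polynomial $P=a\prod(z-\alpha_i)$ with $a>0$, then
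$$M(\alpha):=M(P)=a\prod\max(1,|\alpha_i|).$$

A nonzero $\alpha$ is *non-reciprocal* if $1/\alpha$ is not one of its conjugates. In that case $P$ has no zero on $\mathbf T$ and is coprime to $z^{\deg P}P(1/z)$. Smyth [Smy] proved that then $M(\alpha)\ge\theta_0$, the real root of $z^3=z+1$.

Call a sequence $a(n)\in\mathbf Z^s$ *generic* if, for each nonzero $v\in\mathbf Z^s$, we have $\langle v,a(n)\rangle\ne0$ for large $n$. For a Laurent polynomial $G$ in $s$ variables, put $G_n(z)=G(z^{a_1(n)},\dots,z^{a_s(n)})$.

**Theorem 1.1.** *Let $a(n)$ be generic, and let $G,H$ be nonzero Laurent polynomials over $\mathbf Q$.*

*(i) (Lawton [Law]) $M(G_n)\to M(G)$.*

*(ii) (Bombieri–Zannier; see [Sch, Appendix] and [BMZ]) If $G$ and $H$ are coprime, then for large $n$ every common zero of $G_n$ and $H_n$ in $\mathbf C^*$ is a root of unity.*

**1.2. – Amoebas –** The *amoeba* of a complex Laurent polynomial $G\neq0$ is the image of its zero set in $(\mathbf C^*)^s$ under the map $\mathrm{Log}\,z=(\log|z_i|)_i$. It is a closed set. The *Ronkin function* $N_G(u)$ is the mean of $\log|G|$ on the torus $\mathrm{Log}^{-1}(u)$.

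**Theorem 1.2.** [GKZ, Chapter 6], [PR] *The components of the complement of the amoeba are convex. The function $N_G$ is convex, and any connected open set on which it is affine is disjoint from the amoeba.*

**1.3. – Sums of $S$-units –** Absolute values on a number field are normalized so that the product formula holds without multiplicities.

**Theorem 1.3.** [Eve, Theorem 2] *Let $\Sigma$ be a finite set of places of a number field, containing the archimedean ones. Let $v\in\Sigma$, $r\ge1$ and $\varepsilon>0$. There is $c>0$ such that*
$$|x_1+\dots+x_r|_v\prod_{i}\prod_{w\in\Sigma}|x_i|_w\ \ge\ c\,X^{-\varepsilon}\max_i|x_i|_v$$
*whenever $x_1,\dots,x_r$ are integers of the field with no vanishing nonempty subsum. Here $X$ is the largest modulus of a conjugate of the $x_i$.*

**1.4. – Gaussian weights –** For $\kappa>0$, Poisson summation gives
$$\vartheta_\kappa(t):=\sum_{k\in\mathbf Z}e^{-\kappa(t-k)^2}=\sqrt{\pi/\kappa}\sum_{k\in\mathbf Z}e^{-\pi^2k^2/\kappa}e^{2\pi ikt}.$$
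Hence $w_\kappa:=\vartheta_\kappa/\vartheta_\kappa(0)$ is the characteristic function $\mathbf E\,e^{2\pi ity}$ of a random integer $y$ with
$$0<\mathbf P(y=k)\le\sqrt{\pi/\kappa}\;e^{-\pi^2k^2/\kappa}.\tag{1}$$
For some $c=c(\kappa)>0$ we have
$$e^{-\kappa\|t\|^2}\le w_\kappa(t)\le e^{-c\|t\|^2}.\tag{2}$$
The first inequality comes from $\vartheta_\kappa(t)=e^{-\kappa t^2}\sum_k e^{-\kappa k^2}\cosh(2\kappa kt)$. The second comes from $\mathbf P(y=1)>0$.

Sorting pairs of integers by the parity of their sum gives the classical identity
$$\vartheta_\kappa(s+v)\,\vartheta_\kappa(s-v)=\vartheta_{2\kappa}(s)\,\vartheta_{2\kappa}(v)+\vartheta_{2\kappa}(s+\tfrac12)\,\vartheta_{2\kappa}(v+\tfrac12).\tag{3}$$
We also put
$$\lambda(\kappa,M):=\frac1M\sum_{k\in\mathbf Z}e^{-\kappa k^2/M^2}=\sqrt{\pi/\kappa}\sum_{k\in\mathbf Z}e^{-\pi^2M^2k^2/\kappa}.$$
The second expression shows that $\lambda$ decreases with $M$.

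Finally, let $\rho$ be either a probability measure with nonnegative Fourier transform, or a measure whose density is a nonnegative characteristic function. Then
$$\rho(I)\le2\rho([-r,r])\qquad\text{for every interval }I\text{ of length }r.\tag{4}$$
Indeed, $T(t)=(1-|t|/r)_+$ has nonnegative Fourier transform, so $\int T(t-u)\,d\rho(t)$ is largest at $u=0$.

## 2. A gap for the Mahler measure

**2.1. – Statement –** We order conjugates so that $|\alpha_1|\ge|\alpha_2|\ge\cdots$.

**Theorem 2.1.** *For every $B>1$ and every integer $m\ge0$ there is $\varepsilon>0$ with the following property. Let $\alpha$ be a non-reciprocal algebraic integer with $M(\alpha)\le B$, having more than $m$ conjugates outside the unit circle. Then*
$$M(\alpha)\ge(1+\varepsilon)\,|\alpha_1\cdots\alpha_m|.$$

**Remark 2.2.** The case $m=0$ is the qualitative form of Smyth's theorem, and its extension to reciprocal numbers is Lehmer's problem. We shall use the case $m=1$. Like Salem [Sal] and Smyth, we start from the quotient of the minimal polynomial by its reciprocal. We show that this quotient can be written with boundedly many terms, and then pass to several variables.

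Suppose the theorem is false. Take counterexamples $\alpha^{(n)}$ for which $M(\alpha^{(n)})/|\alpha_1^{(n)}\cdots\alpha_m^{(n)}|\to1$. After passing to a subsequence, and decreasing $m$ if necessary, we may assume that $\alpha^{(n)}_i\to\gamma_i$ with $|\gamma_i|>1$ for $i\le m$. Then
$$M(\alpha^{(n)})\to M_\infty:=|\gamma_1\cdots\gamma_m|.$$

Let $P_n$ be the minimal polynomial of $\alpha^{(n)}$, and put
$$Q_n(z)=\prod_i(1-\alpha_i^{(n)}z),\qquad f_n=P_n/Q_n\in\mathbf Z[[z]].$$
Then $|f_n|=1$ on $\mathbf T$.

Let $b_n$ be the Blaschke product with zeros $1/\alpha_i^{(n)}$ for $i\le m$. The moduli of its Taylor coefficients have sum at most $3^m$. Let $\Theta_n$ be the Blaschke product formed with the other zeros of $Q_n$ in the unit disc, normalized by $\Theta_n(0)>0$. It is not constant, and $\Theta_n(0)\to1$. With norms taken in $L^2(\mathbf T)$,
$$|b_n(0)\Theta_n(0)|\ge1/B,\qquad\|\Theta_n-1\|_2^2=2-2\Theta_n(0)\to0.\tag{5}$$

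**2.2. – A relation of bounded length –** The *length* of a Laurent polynomial is the sum of the moduli of its coefficients.

**Lemma 2.3.** *Along a subsequence, $G_nf_n=H_n$ for nonzero $G_n,H_n\in\mathbf Z[z^{\pm1}]$ of bounded length.*

**Proof.** Arrange the Fourier series of $f_n$ on $\mathbf T$ by decreasing modulus of the coefficients:
$$f_n=\sum_{j\ge1}c_{n,j}z^{k_{n,j}},\qquad|c_{n,j}|\le j^{-1/2}.$$
Along a subsequence, $c_{n,j}\to c_j$ for each $j$, and $\sum|c_j|^2\le1$. Fix $J$ such that $\sum_{j>J}|c_j|^2<(2B^3)^{-2}$.

Let $A=\{0,k_{n,1},\dots,k_{n,J}\}$. The $h$-fold sumset $hA$ has at most $(h+1)^J$ elements. So for some $h$ bounded in terms of $J$, the sets $U=hA$ and $U'=U+A$ satisfy $|U'|\le2|U|$. Consider the family
$$\mathcal F=\{z^k:k\in U'\}\cup\{z^kf_n:k\in U\}.$$
It has $N\le3|U|$ members, and $N$ is bounded independently of $n$.

Let $g$ be a nonzero integer combination of $\mathcal F$. Write its Laurent expansion at the origin as $g=ez^k+\cdots$, with $e\in\mathbf Z\setminus\{0\}$. Since $z^{-k}b_n\Theta_ng$ is holomorphic on the closed disc,
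$$\langle b_n\Theta_ng,z^l\rangle=0\quad(l<k),\qquad\langle b_n\Theta_ng,z^k\rangle=e\,b_n(0)\Theta_n(0).\tag{6}$$
In particular $|e|\le B\|g\|_2$.

We now put $\mathcal F$ in echelon form. Let $k$ be the least order at the origin among the current members. Their coefficients of $z^k$ are bounded integers. Hence a unimodular transformation with bounded entries makes all but one of these coefficients zero. Set the exceptional member aside and repeat.

There are at most $N$ steps, so all the combinations that occur have bounded coefficients. If one of them is the zero function, we obtain the required relation. Here $G_n\ne0$, because distinct monomials are linearly independent.

Suppose instead that, for infinitely many $n$, the process ends with $N$ nonzero functions, of orders $l_1<\dots<l_N$. By (5), (6) and unimodularity,
$$\Delta_n:=\Big|\det\big(\langle b_n\Theta_ng,z^{l_j}\rangle\big)_{g\in\mathcal F,\ j\le N}\Big|\ \ge\ B^{-N}\ \ge\ B^{-3|U|}.\tag{7}$$

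Take $J'>J$ and write $f_n=f'+f''+f'''$, according to the ranges $j\le J$, $J<j\le J'$ and $j>J'$. Replacing $\Theta_n$ by $1$ changes each entry of the matrix by $o(1)$. Deleting $f'''$ then changes each entry by at most $3^mJ'^{-1/2}$. Throughout, the entries have modulus at most $1$.

Next, $f'$ can be removed by row operations, because $z^kf'$ is a linear combination of the monomials of $\mathcal F$ when $k\in U$. By Bessel's inequality, the rows belonging to monomials have norm at most $1$. The other rows now have norm at most $\|f''\|_2$, which is less than $(2B^3)^{-1}$ for large $n$. Hadamard's inequality gives
$$\Delta_n\le(2B^3)^{-|U|}+O(J'^{-1/2})+o(1),$$
where the implied constant is independent of $J'$ and $n$. Since $|U|\geq 1$ is bounded, this contradicts (7) when $J'$, and then $n$, is large. ∎

**2.3. – Proof of Theorem 2.1 –** We proceed in three steps.

*Step 1: passage to several variables.* Take a subsequence along which the coefficients of $G_n$ and $H_n$ are fixed, so that only the exponents vary. Consider the group generated by the sequences of exponents, the constant sequence $1$ and the sequence $(n)$. By a diagonal argument, we may assume that each of its elements is eventually constant or tends to $+\infty$ or to $-\infty$.

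Modulo eventually zero sequences, this group is free abelian and $1$ is primitive in it. Choose a basis $1,a_1,\dots,a_r$, and write $a=(a_1,\dots,a_r)$. Then $\langle v,a(n)\rangle\to\pm\infty$ for every nonzero $v\in\mathbf Z^r$, so $(1,a(n))$ is generic. For large $n$,
$$G_n(z)=G(z,z^{a(n)}),\qquad H_n(z)=H(z,z^{a(n)}),$$
with fixed $G,H\in\mathbf Z[x^{\pm1},y_1^{\pm1},\dots,y_r^{\pm1}]$. After dividing by their greatest common divisor, we may assume that $G$ and $H$ are coprime in this ring.

Put $G^*(x,y)=G(1/x,1/y)$. Since $|G_n|=|H_n|$ on $\mathbf T$, genericity gives $GG^*=HH^*$. Thus $G$ divides $H^*$ and $H$ divides $G^*$, so $H$ is $G^*$ times a unit. Therefore
$$G\text{ and }G^*\text{ are coprime.}\tag{8}$$
In particular $G$ is primitive, and so is $G_n$ for large $n$.

From $G_nP_n=H_nQ_n$ we get $G_n=Q_nC_n$ and $H_n=P_nC_n$, with $C_n\in\mathbf Z[z^{\pm1}]$ primitive. Theorem 1.1(ii) gives $M(C_n)=1$ for large $n$. Theorem 1.1(i) then gives $M(G)=M_\infty$.

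*Step 2: a zero-free region.* After multiplying $G$ by a monomial, we can write
$$G(x,y)=g_0(x)+\sum_{v\in V}g_v(x)y^v,$$
where $g_0\in\mathbf Z[x]$, $g_0(0)\ne0$, and $\langle v,a(n)\rangle\to+\infty$ for each $v\in V$. Then $G_n\to g_0$ locally uniformly in the open unit disc. By Hurwitz's theorem, $g_0$ is divisible by $\prod_{i\le m}(1-\gamma_ix)$ in $\mathbf C[x]$. Since $|g_0(0)|\ge1$, Jensen's formula gives
$$M(g_0)\ge M_\infty=M(G).\tag{9}$$

Consider the open convex cone
$$\mathcal C=\{u\in\mathbf R^r:\langle v,u\rangle<0\text{ for all }v\in V\}.$$
It contains $-a(n)$ for large $n$. For $x\in\mathbf T$ with $g_0(x)\ne0$, let $N_x$ be the Ronkin function of $G(x,\cdot)$. Along each ray in $\mathcal C$ from the origin, $N_x$ is convex and tends to $\log|g_0(x)|$, so it is nonincreasing. Thus
$$N_x(0)\ge N_x(u)\ge\log|g_0(x)|\qquad(u\in\mathcal C).$$
The two outer terms have means $\log M(G)$ and $\log M(g_0)$ over $x\in\mathbf T$. By (9), $N_x$ is constant on $\mathcal C$ for almost every $x$. For these $x$, Theorem 1.2 shows that $G(x,\cdot)$ has no zero in the domain $\mathrm{Log}^{-1}(\mathcal C)$.

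Now let $x_0\in\mathbf T$ be arbitrary. By Hurwitz's theorem in several variables, $G(x_0,\cdot)$ either has no zero in that domain or vanishes identically. In the second case $x_0$ is algebraic and its minimal polynomial divides $G$. That polynomial also divides $G^*$, since $1/x_0=\bar x_0$, and this contradicts (8). Hence $\{0\}\times\mathcal C$ lies in a single component $\Omega$ of the complement of the amoeba of $G$.

*Step 3: conclusion.* Fix $u_0\in\mathcal C$. As $\Omega$ is open, $(-\delta,u_0)\in\Omega$ for some $\delta>0$.

Let $z$ be a zero of $\Theta_n$, and put $\sigma=-\log|z|$. Since $\Theta_n(0)\le|z|<1$, we have $0<\sigma<\delta$ for large $n$. Since $G_n(z)=0$, the point $(-\sigma,-\sigma a(n))$ lies in the amoeba of $G$. On the other hand,
$$(-\sigma,-\sigma a(n))=\frac\sigma\delta(-\delta,u_0)+\Big(1-\frac\sigma\delta\Big)(0,u),\qquad u=-\frac{\sigma}{1-\sigma/\delta}\Big(a(n)+\frac{u_0}\delta\Big),$$
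and $u\in\mathcal C$ for large $n$. So this point lies in the convex set $\Omega$, a contradiction. ∎

## 3. Integrability of the Fourier transform

**3.1. – Statement and outline –** The following theorem does not require $\beta$ to be non-reciprocal.

**Theorem 3.1.** *Let $\beta>1$ be algebraic, and let $\kappa>0$ satisfy $\beta\,\lambda(\kappa,M(\beta))<1$. Then, for every $A>0$,*
$$\int_{|\xi|>\beta^n}\exp\Big(-\kappa\sum_{j\ge1}\|\xi\beta^{-j}\|^2\Big)\,d\xi=O(n^{-A}).$$

We first show that the $n$-th scale increases a majorant of the integral by a factor $1+O(n^{-\gamma})$. For this we align disjoint blocks of digits at a common scale, as in [Var], [Kit] and [KK1]. The exponent $\gamma$ may be very small. We then improve it using the Subspace Theorem.

Fix $\kappa_0<\kappa$ such that $\lambda:=\lambda(\kappa_0,M(\beta))$ still satisfies $\beta\lambda<1$. This forces $M(\beta)>\beta$. Put $w=w_{\kappa_0}$ and $w'=w_{\kappa-\kappa_0}$, and let $P$ be the primitive minimal polynomial of $\beta$. Constants in this section may depend on $\beta$, $\kappa$ and $\kappa_0$.

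**3.2. – Preliminary to the proof of Theorem 3.1 –** A *weight* is a product $W(t)$ of factors $w(s_jt)$ or $w'(s_jt)$, with $\sum s_j^2<\infty$. A weight is a nonnegative characteristic function. Hence, for $a>0$ and $u\in\mathbf R$,
$$R_W(a,u):=\frac{\int e^{-a(t-u)^2}W(t)\,dt}{\int e^{-at^2}W(t)\,dt}\le1.$$
The first lemma uses Ginibre's duplication of variables [Gin]; compare [RS].

**Lemma 3.2.** *For any weights $W_1,W_2$,*
$$R_{W_1W_2}(a_1+a_2,u)\le R_{W_1}(a_1,u)\,R_{W_2}(a_2,u).$$

**Proof.** By dominated convergence we may assume that the products are finite. On $\mathbf R^2$, put $q(x)=x_1-x_2$ and $l(x)=2u(a_1x_1+a_2x_2)$. For $K\ge0$, let $\Psi(K)$ be the mean of $\cosh l$ under the probability with density proportional to
$$\rho_K(x)=e^{-a_1x_1^2-a_2x_2^2-Kq(x)^2}\,W_1(x_1)W_2(x_2).$$
As $\rho_K$ is even, $\Psi(K)$ is also the mean of $e^l$. So $e^{-(a_1+a_2)u^2}\Psi(K)$ equals the right side of the inequality at $K=0$, and tends to the left side as $K\to\infty$. It remains to show that $-\Psi'(K)=\mathrm{Cov}(\cosh l,q^2)$ is nonnegative.

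Express the covariance with two independent copies, written as $s+v$ and $s-v$. It becomes a positive multiple of
$$\iint q(s)\sinh l(s)\;q(v)\sinh l(v)\;\rho_K(s+v)\rho_K(s-v)\,ds\,dv.$$
By (3) and the parallelogram law, $\rho_K(s+v)\rho_K(s-v)$ is a finite sum of terms $\phi(s)\phi(v)$, with $\phi$ real and of Gaussian decay. The integral is therefore a sum of squares. ∎

**Lemma 3.3.** *There are $\delta,c,C>0$ such that, for each large integer $\ell$, some integer $g\in[\delta\ell,C\ell]$ has the following property: the weight $W(t)=\prod_{j=g}^{g+\ell-1}w(t\beta^j)$ satisfies $R_W(\pi^2,u)\le1-c$ for all $u\in[1,\beta]$.*

**Proof.** Let $Y=\sum_{j=0}^{\ell-1}y_j\beta^j$, where the $y_j$ are independent with characteristic function $w$. Put
$$\sigma_g=\mathbf P\big(|\beta^gY|\le1/(4\beta)\big).$$
Since $\mathbf EY^2=O(\beta^{2\ell})$, Chebyshev's inequality and (4) give $\sigma_g\ge c_1\beta^{-\ell-g}$ for $g\geq0$.

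We next bound $\mathbf P(Y=0)$; a related Gaussian estimate for entropy appears in [BV]. The event $Y=0$ means that $\sum y_jz^j=PS$ for some $S=\sum_{j<\ell}s_jz^j\in\mathbf Z[z]$. Reflecting zeros of $P$ in $\mathbf T$ gives a real polynomial $\widetilde P$ with $|\widetilde P|=|P|$ on $\mathbf T$ and $\widetilde P(0)=M(\beta)$. Thus
$$\sum y_j^2=\|\widetilde PS\|_2^2\ge\sum_{j<\ell}\big(M(\beta)s_j+r_j\big)^2,$$
where $r_j$ is real and depends only on $s_0,\dots,s_{j-1}$. Apply (1) and sum over $s_{\ell-1},\dots,s_0$ in this order. Each sum is largest when $r_j=0$, since the functions $\vartheta$ are largest at $0$. We obtain $\mathbf P(Y=0)\le\lambda^\ell$.

Outside an event of probability $O(\ell e^{-c_2\ell^2})$, all $|y_j|$ are at most $\ell$. In that case Liouville's inequality shows that $Y=0$ or $|Y|\ge e^{-C_1\ell}$. So, for a suitable $C$ and all large $\ell$, we have $\sigma_{\lfloor C\ell\rfloor}\le2\lambda^\ell$.

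Choose $0<\delta<C$ with $\beta^{1+\delta}\lambda<1$. Then $\sigma_{\lfloor C\ell\rfloor}/\sigma_{\lceil\delta\ell\rceil}$ is exponentially small in $\ell$. Hence $\sigma_{g+1}\le(1-c_3)\sigma_g$ for some $g\in[\delta\ell,C\ell]$.

With $Z=\beta^gY$, we have
$$1-R_W(\pi^2,u)=\frac{\mathbf E\big[(1-\cos2\pi uZ)\,e^{-Z^2}\big]}{\mathbf E\,e^{-Z^2}}.$$
The event $1/(4\beta^2)<|Z|\le1/(4\beta)$ contributes at least $c_4(\sigma_g-\sigma_{g+1})$ to the numerator. The denominator is $O(\sigma_g)$ by (4). ∎

For a set $\mathcal J$ of positive integers, put
$$F_{\mathcal J}(\xi)=\prod_{j\ge1}w(\xi\beta^{-j})\prod_{j\in\mathcal J}w'(\xi\beta^{-j}),\qquad I_n(\mathcal J)=\int_{|\xi|\le\beta^n}F_{\mathcal J}(\xi)\,d\xi.$$

**Proposition 3.4.** *There are $C>0$ and $\gamma\in(0,1/2]$ such that, for all $\mathcal J$ and all $n\ge1$,*
$$I_{n+1}(\mathcal J)\le(1+Cn^{-\gamma})\,I_n(\mathcal J).$$

**Proof.** The weight $W(t)=F_{\mathcal J}(t\beta^n)$ contains the factors $w(t\beta^j)$ for $0\le j<n$. Apply Lemma 3.3 to lengths $\ell$ in a geometric progression of large fixed ratio. This gives $k\ge c_1\log n-O(1)$ disjoint blocks of these factors.

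Collect all the remaining factors into one further weight. With $a=(k+1)\pi^2$, Lemma 3.2 gives $R_W(a,u)\le(1-c)^k$ for $u\in[1,\beta]$. Integrating over $u$ and using (4), we get
$$\int_1^\beta W\le C_1\sqrt a\,(1-c)^k\int e^{-t^2}W(t)\,dt\le C_2\sqrt a\,(1-c)^k\int_{-1}^1W.$$
The proposition follows on returning to the variable $\xi$. ∎

The last lemma counts failures of a linear recurrence under rounding, as is also done in [CFMZ]. The Subspace Theorem is applied in the manner of Corvaja and Zannier's work on lacunary series [CZ].

**Lemma 3.5.** *Let $E(m)=\min_{1\le t\le\beta}\sum_{j=0}^{m-1}\|t\beta^j\|^2$. Then $E(m)/\log m\to\infty$.*

**Proof.** All estimates below are uniform in $t\in[1,\beta]$. Write $P=\sum e_iz^i=(z-\beta)\sum q_iz^i$. For $j\in\mathbf Z$, let $a_j$ be an integer nearest to $t\beta^j$, and put
$$c_j=\sum_ie_ia_{j+i},\qquad S_j=\beta^{-j}\sum_iq_ia_{j+i}=\sum_{i<j}c_i\beta^{-i-1}.$$
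The $c_j$ are bounded integers, and they vanish below a fixed index. If $c_j\ne0$, then $\|t\beta^{j+i}\|\ge1/\sum_k|e_k|$ for some $0\le i\le\deg P$. It is therefore enough to prove the following claim.

*Claim. For each $A\ge1$ there is an integer $L\ge3$ such that, for all large integers $x$, more than $A\log L$ indices $j\in[x,L^2x)$ have $c_j\ne0$.*

Indeed, the claim gives at least $\frac A2\log m-O_A(1)$ such indices in $[0,m)$.

Since $S_j=tP'(\beta)+O(\beta^{-j})$, we have $S_j\ne0$ for large $j$. Since $M(\beta)>\beta$, the field $\mathbf Q(\beta)$ has a place $v$, other than the given real one, with $|\beta|_v>1$. We have
$$|S_j|_v=O(|\beta|_v^{-j}).\tag{10}$$
For finite $v$, this holds because the $a_j$ are integers. For archimedean $v$, the corresponding conjugate of $\sum q_iz^i$ vanishes at $\beta$, so only the rounding errors contribute.

Suppose that $[x,L^2x)$ contains at most $A\log L$ indices with $c_j\ne0$. They cut $[Lx,L^2x]$ into at most $2A\log L$ intervals. Put $1+\delta=e^{1/(2A)}$. Then there are integers $y,y'\in[Lx,L^2x]$ with $y'\ge(1+\delta)y$ and $c_j=0$ for $y<j<y'$. By (10),
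$$|S_{y+1}|_v=|S_{y'}|_v=O\big(|\beta|_v^{-(1+\delta)y}\big).\tag{11}$$

Now consider
$$S_{y+1}=S_x+\sum_{x\le j\le y}c_j\beta^{-j-1}\ne0.$$
Keep a minimal subfamily of these terms with the same sum. It has at most $1+A\log L$ members and no vanishing nonempty subsum.

Choose an integer $N\ge1$ such that $N\beta$ and $N/\beta$ are algebraic integers. Let $\Sigma$ consist of the archimedean places and those dividing $N$. Then $v\in\Sigma$, and both $N$ and $\beta$ are $\Sigma$-units. We apply Theorem 1.3 to the chosen terms multiplied by $N^{y+1}$.

Here $X\le e^{Cy}$. The number $S_x$ has logarithmic height $O(x)$, so all its absolute values lie between $e^{-Cx}$ and $e^{Cx}$. Each of the other terms is a $\Sigma$-unit times a bounded nonzero integer. Hence, for every $\varepsilon>0$,
$$|S_{y+1}|_v\ge c(\varepsilon,A,L)\,e^{-C'x-C'\varepsilon y}\,|\beta|_v^{-y},$$
where $C'$ depends only on $\beta$. Comparing with (11), and using $x\le y/L$, we get
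$$\delta y\log|\beta|_v\le C'(1/L+\varepsilon)\,y+O_{\varepsilon,A,L}(1).$$
As $\delta$ depends only on $A$, we can choose $L$ and $\varepsilon$ so that this fails for all large $x$. ∎

**Proof of Theorem 3.1.** Let $\mathcal N$ be the set of all positive integers. By (2), the integrand is at most $F_{\mathcal N}$. For large $n$, put $m=\lfloor n^\gamma\rfloor$ and $\mathcal J=\mathcal N\setminus(n-m,n]$. Again by (2),
$$F_{\mathcal N}(\xi)\le e^{-cE(m)}F_{\mathcal J}(\xi)\quad\text{if }\beta^n<|\xi|\le\beta^{n+1},$$
$$F_{\mathcal J}(\xi)\le CF_{\mathcal N}(\xi)\quad\text{if }|\xi|\le\beta^{n-m}.$$
Applying Proposition 3.4 $m+1$ times gives $I_{n+1}(\mathcal J)\le C_1I_{n-m}(\mathcal J)$. Therefore
$$I_{n+1}(\mathcal N)-I_n(\mathcal N)\le e^{-cE(m)}I_{n+1}(\mathcal J)\le C_2\,e^{-cE(m)}I_n(\mathcal N).$$
By Lemma 3.5, $e^{-cE(m)}=O(n^{-A-1})$ for every $A>0$. So $I_n(\mathcal N)$ is bounded, and its increments are $O(n^{-A-1})$. ∎

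## 4. The singular Bernoulli convolutions

**4.1. – General case –** Extend $p$ by zero to $\mathbf Z$, and put $V(p)=\sum_i|p_i-p_{i-1}|$. For a unimodal vector, $V(p)=2\max p_i$. In particular $V(p)=2/d$ for the uniform vector.

**Theorem 4.1.** *For every $B>1$ there is $\eta>0$ such that the following holds whenever $V(p)\le\eta$ and $\beta\in(1,B]\setminus\mathbf Z$ is algebraic and non-reciprocal.*

*(i) If $\beta$ is a PV number, then $\mu_{\beta,p}$ is singular.*

*(ii) Otherwise $\mu_{\beta,p}$ has a continuous density, whose modulus of continuity is $O(|\log h|^{-A})$ as $h\to0$, for every $A$.*

**Proof.** Put $\varphi(t)=\sum p_ke^{2\pi ikt}$, so that $\widehat\mu_{\beta,p}(\xi)=\prod_{j\ge1}\varphi(\xi\beta^{-j})$.

(i) This is Erdős's argument, with a choice of frequency that avoids the zeros of $\varphi$. These zeros form finitely many classes $\zeta+\mathbf Z$. For each class with $\zeta\in\mathbf Q(\beta)\setminus\mathbf Q$, choose a $\mathbf Q$-linear form $l$ on $\mathbf Q(\beta)$ with $l(1)=0$ and $l(\zeta)=1$. Only finitely many primes divide denominators of the numbers $l(\beta^j)$, $j\in\mathbf Z$. So, for a large prime $q$, none of the numbers $l(q\beta^j)$ equals $1$.

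Moreover $\beta^j$ is irrational for $j\ne0$, and $\varphi(q)=1$. Hence $\varphi(q\beta^j)\ne0$ for all $j\in\mathbf Z$. Since $\|q\beta^j\|$ decays geometrically as $j\to\pm\infty$, the sequence $|\widehat\mu_{\beta,p}(q\beta^n)|$ has a positive limit. The measure is thus not absolutely continuous, and it is singular by the law of pure types.

(ii) Let $\varepsilon\in(0,1]$ be given by Theorem 2.1 for the bound $2B$ and $m=1$. We claim that $M(\beta)\ge(1+\varepsilon)\beta$. This is clear if $M(\beta)\ge2\beta$. Otherwise $\beta$ is an algebraic integer with $M(\beta)\le2B$. It is not a PV number and has no conjugate on $\mathbf T$, so it has at least two conjugates outside the unit circle. Theorem 2.1 then gives the claim.

Since $\lambda$ decreases with $M$,
$$\beta\lambda(\kappa,M(\beta))\le\frac1{1+\varepsilon}\sum_{k\in\mathbf Z}e^{-\kappa k^2/(2B)^2}<1\tag{12}$$
for some $\kappa$ depending only on $B$.

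We check next that $|\varphi(t)|\le e^{-\kappa\|t\|^2}$ when $\eta$ is small in terms of $\kappa$. We may assume $0<t\le1/2$. Summation by parts gives $|\varphi(t)|\le\eta/(4t)$. This is at most $\sqrt\eta/4$ for $t\ge\sqrt\eta$, and at most $1/2$ for $\eta/2\le t\le\sqrt\eta$. Both bounds suffice for small $\eta$.

For $t<\eta/2$, choose an integer $N$ with $Nt\in[\eta/2,\eta]$. The inequality $1-\cos Nx\le N^2(1-\cos x)$ gives
$$1-|\varphi(t)|^2\ge N^{-2}\big(1-|\varphi(Nt)|^2\big)\ge\frac{3t^2}{4\eta^2},$$
which also suffices.

Theorem 3.1 now gives $\int_{|\xi|>R}|\widehat\mu_{\beta,p}|=O((\log R)^{-A})$. The assertion follows by Fourier inversion, splitting the integral at $R=h^{-1/2}$. ∎

**Corollary 4.2.** *There is an absolute constant $k$ with the following property. If $\beta\in(1,2)$ is algebraic, non-reciprocal and not a PV number, then $\widehat\nu_\beta\in L^k(\mathbf R)$. Moreover, the convolution power $\nu_\beta^{*(k+1)}$ has a continuous density which is positive in the interior of its support.*

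**Proof.** Since $|\cos\pi t|\le e^{-\pi^2\|t\|^2/2}$, the first assertion follows from Theorem 3.1 and (12) with $B=2$. Thus $\nu_\beta^{*k}$ has a continuous density $f$. The support of $\nu_\beta$ is an interval $[0,a]$, so $f$ is positive on a dense open subset of $[0,ka]$. Hence the continuous function $\int f(x-y)\,d\nu_\beta(y)$ is positive for $0<x<(k+1)a$. ∎

In particular, near each interior point this measure is comparable with Lebesgue measure. It therefore has a local Gibbs structure of the kind considered in [OST, Section 4], and local dimension $1$ throughout the interior.

**Remark 4.3.** (1) The proof of Theorem 2.1 uses compactness and gives no numerical value for $\varepsilon$, $\eta$ or $k$.

(2) Non-reciprocity is used only to obtain $M(\beta)\ge(1+\varepsilon)\beta$. So the conclusion of Theorem 4.1(ii) also holds for reciprocal $\beta\le B$ satisfying this inequality. The algebraic bases left undecided are the reciprocal algebraic integers with $M(\beta)<(1+\varepsilon)\beta$ that are not PV numbers. They include the Salem numbers.

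(3) For transcendental $\beta\le B$ and small $\eta$, the measure has dimension $1$ by [KK1]. We do not prove that it is absolutely continuous.

**4.2. – Case of two digits –** For small bases, the gap can be made explicit.

**Theorem 4.4.** *Let $\beta\in(1,4/3]$ be algebraic and non-reciprocal. Then $\nu_\beta$ is singular if $\beta=\theta_0$, and has a density in $L^2(\mathbf R)$ otherwise.*

The first assertion is Erdős's. The second is a consequence of Theorem 3.1 and the following lemma.

**Lemma 4.5.** *If $\beta\in(1,4/3]$ is algebraic and non-reciprocal, and $\beta\ne\theta_0$, then $M(\beta)\ge1.009\,\beta$.*

**Proof.** Suppose that $M(\beta)<1.009\,\beta$. Then $\beta$ is a unit, and Smyth's theorem gives $\beta>1.3129$. Put $r=1/\beta\in[0.75,0.762]$.

As in Section 2, let $f=\pm P/Q=1+a_1z+a_2z^2+\cdots\in\mathbf Z[[z]]$. Let $b=(r-z)/(1-rz)$, and let $\Theta$ be the Blaschke product formed with the other poles of $f$ in the disc, with $t:=\Theta(0)=\beta/M(\beta)$. Then $b\Theta f$ is a Blaschke product with constant term $c=1/M(\beta)$. We have
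$$t>0.991,\qquad\|\Theta-t\|_2=\sqrt{1-t^2}<0.1333,\qquad c>0.743.$$

We shall use the following observation twice. Let $G,H$ be polynomials with $|G|=|H|$ on $\mathbf T$. Suppose that $Gf-H=ez^l+\cdots$, with $|e|\ge1$ and $l\ge N\geq1$. Write $\tau_N(\cdot)$ for the $\ell^2$ norm of the Taylor coefficients of index at least $N$. Then
$$c\le2\tau_N(Hb\Theta)\le2\big(\tau_N(Hb)+0.1333\,\|H\|_\infty\big).\tag{13}$$
Indeed, $Gb\Theta f$ and $Hb\Theta$ have the same $L^2$ norm and the same coefficients of index less than $N$. So they have the same $\tau_N$, while their difference has a coefficient $ec$. The second inequality follows by writing $\Theta=t+(\Theta-t)$.

If $a_1=0$, take $G=H=1-rz$ and $N=2$. Then (13) gives $c<0.48$, which is false. So $a_1\ne0$.

We show next that $a_1=a_2=a_3=1$. Write $bf=\sum u_jz^j$. A holomorphic function bounded by $1$ on the disc, with constant term $x$, has all its other coefficients bounded by $1-|x|^2$. Applying this to $\Theta$ and to $\Theta\cdot bf$ gives
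$$0.991\,|u_j|\le0.448+0.018\sum_{i<j}|u_i|\qquad(j\ge1).$$
In particular $|u_j|<0.48$ as long as $\sum_{i<j}|u_i|\le1.2$.

If $a_i=1$ for $1\le i<j$, then $u_j=a_jr-(1+r)(1-r^j)$. For $j=1,2,3$, the number $(1+r)(1-r^j)$ lies in
$$[0.41,\,0.44],\qquad[0.73,\,0.77],\qquad[0.98,\,1.012]$$
respectively. Starting from $u_0=r$, we obtain in turn $a_1=1$ with $|u_1|<0.36$, then $a_2=1$ with $|u_2|<0.04$, and finally $a_3=1$.

Now take $G=1-z^2-z^3$, $H=1+z-z^3$ and $N=4$. We have $H/G=1+z+z^2+z^3+O(z^4)$. Also $f\ne H/G$, because $f$ has a pole at $1/\beta$ and $\beta\ne\theta_0$. So (13) applies.

On $\mathbf T$, with $x=\mathrm{Re}\,z$, we have $|H|^2=5+8x-4x^2-8x^3<7.07$. Hence $\|H\|_\infty<2.66$. For $j\ge4$, the $j$-th coefficient of $Hb$ is $H(\beta)(r-\beta)r^j$. Since $|H(\beta)|<0.05$,
$$\tau_4(Hb)=|H(\beta)|\,r^3\sqrt{1-r^2}<0.015.$$
Thus (13) gives $c<2(0.015+0.355)=0.74$, a contradiction. ∎

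**Proof of Theorem 4.4.** Let $\beta\ne\theta_0$. By Lemma 4.5, and since $(1.009\,\beta)^2<1.81$,
$$\beta\lambda(\pi^2,M(\beta))\le\frac1{1.009}\sum_{k\in\mathbf Z}e^{-\pi^2k^2/1.81}<\frac{1.0086}{1.009}<1.$$
As $\cos^2\pi t\le e^{-\pi^2\|t\|^2}$, Theorem 3.1 shows that $\widehat\nu_\beta\in L^2(\mathbf R)$. ∎
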